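# General Norm Regression and Subcubic Convex Minimization via Linear Sketching

Claude

*Autonomous unpublished manuscript*

## Abstract

We study linear regression with an $n\times d$ data matrix when the loss is an arbitrary norm, or an arbitrary Lipschitz convex function, given by a first-order oracle. Cutting plane methods solve this problem to high accuracy in $\widetilde O(nd^2)$ time. We give a randomized algorithm that uses $\widetilde O(nd^{1.94})$ arithmetic operations and $\widetilde O(d^{1.76})$ oracle calls, with polylogarithmic dependence on the accuracy and the conditioning. This answers a question of Song, Wang, Yang, Zhang and Zhong, who asked whether linear sketching can accelerate regression under a general norm. The bound has no additive $\mathrm{poly}(d)$ term. Taking $n=d$, every Lipschitz convex function on $\mathbb R^d$ with a nearly linear time first-order oracle can be minimized to high accuracy in $\widetilde O(d^{2.94})$ time. To our knowledge, this is the first subcubic bound for general convex minimization.

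## 1 Introduction

Given $A\in\mathbb R^{n\times d}$ with $n\ge d$, a vector $b\in\mathbb R^n$ and a convex loss $\mathcal L:\mathbb R^n\to\mathbb R$, linear regression asks us to minimize

$$f(x)=\mathcal L(Ax-b). \tag{1}$$

Sketching and sampling give fast algorithms for least squares [Sar06, CW13], $\ell_p$ norms [CP15], $M$-estimators [CW15] and Orlicz norms [ALS+18, SWY+19, MMWY22]. Interior point methods give fast algorithms when the loss is described by a linear program or splits into small blocks [LSZ19, BLSS20, LPT+25]. All of these results use the way the loss acts on coordinates.

Song, Wang, Yang, Zhang and Zhong [SWY+19] looked for one sketching method that covers many losses. They obtained an approximation algorithm for all norms that are invariant under permutations and sign changes, and they closed by asking whether symmetry can be dispensed with.

**Problem 1.** *Does linear sketching give a faster regression algorithm for every norm?*

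A general norm has no short description, so we access it through a *first-order oracle*. On input $y$, the oracle returns $\mathcal L(y)$ and a subgradient of $\mathcal L$ at $y$, in time $\mathcal T$.

The fastest high-accuracy algorithms known in this model are cutting plane methods [Vai96, LSW15, JLSW20]. They take $\widetilde O(d)$ steps, and each step multiplies a vector by $A$, by $A^\top$ and by a dense $d\times d$ matrix. The total is $\widetilde O(nd^2)$ for dense data, and $\widetilde O(d^3)$ even if $A=I$. Fast matrix multiplication does not directly help, since each vector depends on the preceding oracle answer. Jiang, Lee, Song and Wong [JLSW20], who work with a separation oracle, gave evidence that their cost of $d^2$ per step cannot be improved. Subgradient methods avoid the dense $d\times d$ matrix, but their running time is polynomial in the inverse accuracy.

We show that for a convex function, sketching lets us perform polynomially many cutting plane steps at nearly the price of one matrix-vector product. This answers Problem 1 and breaks the cubic bound.

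**Notations.** We count arithmetic operations on real numbers, including square roots and draws of standard Gaussians. The notation $\widetilde O$ hides powers of $\log(2d/\varepsilon)$, and of $\log\kappa$ in Theorem 1. For a positive definite matrix $H$, we write $\|x\|_H=\sqrt{x^\top Hx}$. We use $\preceq$ for the Loewner order, $\|\cdot\|_F$ for the Frobenius norm, and $t_+$ for $\max\{t,0\}$.

### 1.1 Our Contributions

**Algorithm for General Norms.** The first result requires neither symmetry nor monotonicity of the norm.

**Theorem 1.** *Let $\|\cdot\|$ be a norm on $\mathbb R^n$, given by a first-order oracle and a number $\kappa$ with $\|y\|_2\le\|y\|\le\kappa\|y\|_2$ for all $y$. Given $A$, $b$ and $\varepsilon\in(0,1)$, one can compute $\hat x$ such that, with probability at least $0.9$,*

$$\|A\hat x-b\|\le(1+\varepsilon)\min_x\|Ax-b\|,$$

*using $\widetilde O(d^{1.76})$ oracle calls and $\widetilde O(nd^{1.94})$ further operations.*

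Every norm satisfies the hypothesis for some $\kappa$ after rescaling.

**Algorithm for General Convex Losses.** Theorem 1 follows from the next statement.

**Theorem 2.** *Let $\mathcal L$ be convex and given by a first-order oracle, and suppose the function $f$ in (1) is $G$-Lipschitz. Given $A,b,G,R$ and $\varepsilon\in(0,1)$, one can compute $\hat x$ with $\|\hat x\|_2\le R$ such that, with probability at least $0.9$,*

$$f(\hat x)\le\min_{\|x\|_2\le R}f(x)+\varepsilon GR,$$

*using $\widetilde O(d^{1.76})$ oracle calls and $\widetilde O(nd^{1.94})$ further operations.*

**Subcubic Convex Minimization.** Taking $A=I$ and $b=0$ gives the following.

**Corollary 3.** *A $G$-Lipschitz convex function on $\mathbb R^d$ can be minimized over a ball of radius $R$ to additive error $\varepsilon GR$, with probability at least $0.9$, in time $\widetilde O(d^{2.94}+d^{1.76}\mathcal T)$.*

One application is submodular minimization, for which cutting plane methods use $\widetilde O(d^2)$ evaluations and $\widetilde O(d^3)$ further operations [LSW15].

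**Corollary 4.** *A submodular function on $d$ elements with integer values in $[-U,U]$ can be minimized exactly, with probability at least $0.9$, using $d^{2.76}\,\mathrm{polylog}(dU)$ evaluations and $d^{2.94}\,\mathrm{polylog}(dU)$ further operations.*

**Table 1: Comparison among regression algorithms.** Logarithmic factors are omitted.

| Reference | Loss function | Guarantee | Time |
|---|---|---|---|
| [SWY+19] | Orlicz norms of at most quadratic growth | $1+\varepsilon$ | $\mathrm{nnz}(A)+\mathrm{poly}(d/\varepsilon)$ |
| [SWY+19] | Symmetric norms | $\sqrt d$ times a modulus of the norm | $\mathrm{nnz}(A)+\mathrm{poly}(d)$ |
| [BLSS20] | $\ell_\infty$ norm | High accuracy | $nd+d^3$ |
| [LSW15, JLSW20] | Any Lipschitz convex loss | High accuracy | $nd^2+d\,\mathcal T$ |
| **Theorems 1, 2** | Any Lipschitz convex loss | High accuracy | $nd^{1.94}+d^{1.76}\mathcal T$ |

Our algorithm makes more oracle calls than cutting plane methods do, and it does not exploit sparsity of $A$. Its total time is $\widetilde O(nd^{1.94})$ whenever $\mathcal T\le nd^{0.18}$. It does not solve feasibility problems that are given only by a separation oracle. We have not optimized the exponents.

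### 1.2 Technical Overview

By binary search, it is enough to find a point where $f$ is at most about a given level $\gamma$. An oracle call at $z$ yields an affine function $\ell_z\le f$ with $\ell_z(z)=f(z)$, and hence a valid cut $\ell_z\le\gamma$.

**A Cutting Plane Method That Can Be Sketched.** We first design a cutting plane method whose whole run consists of $\widetilde O(d)$ rank-one updates to a matrix $H$. A cut that passes near the center $w$ is absorbed by an online Newton step [HAK07]. When the slack of an old cut doubles, we halve its contribution to $H$. Acting on doubled slacks, and counting cuts by a determinant, go back to Atkinson and Vaidya [AV95]. The gain from halving is related to the increasing learning rates of [LWZ18].

Suppose that a long list of cuts is available in advance. Then $\tau$ consecutive updates can be chosen correctly by looking only at a Gaussian sketch of dimension $\widetilde O(\tau^5)$. We apply them to the true state together, by rectangular matrix multiplication, as is done for the low-rank updates in [CLS19, JLSW20]. For $\tau\approx d^{0.062}$, this costs about as much as one matrix-vector product.

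**Obtaining Cuts in Advance.** The main difficulty is that a cutting plane method queries the oracle at its current center, which is not known in advance. We never query there. We instead keep a Gaussian distribution, the *cloud*, and move it slowly toward the center. If $X'=(1-\lambda)X+\lambda W$, then

$$f(X')=\ell_{X'}(X')\le(1-\lambda)f(X)+\lambda\,\ell_{X'}(W). \tag{2}$$

So if the cuts obtained from the moved cloud hold near the center, the excess of $f$ over $\gamma$ shrinks by a factor $1-\lambda$. For small $\lambda$, the moved cloud hardly depends on the next $\tau$ updates, and we can sample it before making them. With few exceptions, each list of samples therefore either supports $\tau$ updates or lets the cloud descend. Inequality (2) is where we need a convex function rather than a separation oracle.

Querying at running averages comes from [NS15, Cut19]. Gaussian smoothing, and the reuse of samples after a small shift, come from parallel convex optimization [DBW12, BJL+19, CJJ+23, JST24]. The bounds in those works are polynomial in $1/\varepsilon$.

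**Keeping the Cloud Wide.** The step $\lambda$ is limited by the width of the cloud relative to the ellipsoid of $H$. The direct bound gives $\lambda\approx1/d$, which is too slow. However, only $\widetilde O(d^{2/3})$ cuts ever lose more than a factor $d^{1/3}$ of their contribution to $H$. We widen the cloud along its worst direction at each move, and a determinant argument bounds the number of moves by $\widetilde O(\tau^{3/2}d^{2/3})$.

**Finding Rare Cuts.** We must detect violated cuts that have polynomially small probability under the cloud. Multiplying enough independent samples by $A$ would be too slow. We multiply a few samples and take many signed sums of them, each costing $\widetilde O(n)$. Hypercontractivity shows that these sums hit rare events, in the spirit of the subspace sampling theorem of Klartag and Regev [KR11]. Sample compression [LW86] then transfers guarantees from the samples to the cloud.

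## 2 A Sketched Cutting Plane Method

In Sections 2 and 3 we fix $\varepsilon\in(0,1)$ and a level $\gamma$, and make the following assumption.

**Assumption 1.** The function $f$ in (1) is convex and $1$-Lipschitz, and $f(u^*)\le\gamma-\varepsilon$ for some $u^*$ with $\|u^*\|_2\le1$.

Thus $f\le\gamma$ on the ball $\mathcal B$ of radius $\varepsilon$ around $u^*$. For a sufficiently large absolute constant $C$, set

$$L=\lceil C\log(2d/\varepsilon)\rceil,\quad \beta=\frac1L,\quad \delta=\frac{\beta}{160},\quad T=dL^5,\quad \tau=\lceil d^{0.062}\rceil,\quad k=\tau^5L^2.$$

We take $C$ so large that each fixed polynomial in $d$, $L$ and $1/\varepsilon$ that occurs below is at most $e^{L/10}$.

**States and Operations.** The method has two operations, each of which changes $H$ by a rank-one matrix.

**Definition 1.** A *state* consists of a center $w\in\mathbb R^d$, affine functions $r_1,\dots,r_m$ with gradients $a_1,\dots,a_m$, and *scales* $s_1,\dots,s_m\in\{1,2,4,\dots\}$. Its *weight* is $\sum_js_j$, and its matrices are

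$$H=I+\sum_j\frac{\beta}{s_j}a_ja_j^\top,\qquad M=I+\beta\sum_ja_ja_j^\top.$$

The initial state has $w=0$ and $m=0$.

**Definition 2.** The operation $\mathrm{Relax}(j)$ doubles $s_j$ and does not change $w$. It is *legal* if $r_j(w)\ge s_j/2$.

The operation $\mathrm{Insert}(r)$ appends an affine function $r$ with gradient $a$ and scale $1$, and sets

$$w\leftarrow w+(1-\beta r(w))\,(H+\beta aa^\top)^{-1}a.$$

It is *legal* if the following hold beforehand:

1. $r_j(w)\le 3s_j/2$ for all $j$;
2. $\delta/2\le\|a\|_{H^{-1}}\le\delta$ and $|r(w)|\le\delta$;
3. $r\ge-2\delta$ on $\mathcal B$.

A legal insertion moves $w$ by at most $2\delta$ in the norm $\|\cdot\|_H$. Also, every state satisfies

$$\|a_j\|_{H^{-1}}\le\sqrt{s_j/\beta}. \tag{3}$$

**Lemma 5.** *After any sequence of legal operations from the initial state, the weight is at most $T$. In particular, $H\preceq M\preceq TH$.*

**Running the Method in a Sketch.** Figure 1 takes a list $\mathcal C$ of affine functions $\ell\le f$ and performs one *batch* of operations. Each operation raises the weight by at least one, so a batch has at most $\tau$ operations.

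> **Figure 1: A batch.** The input is a state, a square matrix $F$ with $FF^\top=H^{-1}$, and the list $\mathcal C$.
>
> 1. Draw $S\in\mathbb R^{k\times d}$ with independent $N(0,1/k)$ entries. For an affine function $\psi$, write $\tilde\psi(v)=\psi(w+FS^\top v)$, where $w$ is the input center. Compute $\tilde\psi$ for every $\psi\in\mathcal C\cup\{r_1,\dots,r_m\}$. Set $v=0\in\mathbb R^k$ and $K=I_k$.
> 2. While the weight has grown by less than $\tau$, execute the first case that applies.
>    - (a) Some $j$ has $\tilde r_j(v)\ge s_j$. Record $\mathrm{Relax}(j)$, set $K\leftarrow K-\frac{\beta}{2s_j}\nabla\tilde r_j\nabla\tilde r_j^\top$, and double $s_j$.
>    - (b) Some $\ell\in\mathcal C$ has $t+2\nu>\gamma$, where $t=\tilde\ell(v)$ and $\nu=\sqrt2\,\|\nabla\tilde\ell\|_{K^{-1}}$. Record $\mathrm{Insert}(r)$ for $r=\delta(t-\ell)/\nu$, and append $\tilde r$ with scale $1$. Set $K\leftarrow K+\beta\nabla\tilde r\nabla\tilde r^\top$, and then $v\leftarrow v+K^{-1}\nabla\tilde r$.
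>    - (c) Otherwise declare the batch *clean* and leave the loop.
> 3. Apply the recorded operations to the input state. Denote the new center and matrices by $w',H',M'$.

**Lemma 6.** *Suppose the input state was reached by legal operations and $|\mathcal C|\le e^{L/10}$. With probability at least $1-e^{-L}$ over $S$, all recorded operations are legal, and if the batch is clean then*

$$H'\succeq H/\tau,\qquad\|w'-w\|_H\le\tau^{3/2},\qquad \ell(w')+\|\nabla\ell\|_{H'^{-1}}\le\gamma\ \text{ for all }\ell\in\mathcal C.$$

## 3 Linear Regression for General Convex Losses

A convex function is differentiable almost everywhere, and each of our sample points has a density. Hence, almost surely, an oracle call at $Az-b$ determines

$$\ell_z(u)=f(z)+\langle\nabla f(z),u-z\rangle,$$

whichever subgradient the oracle returns. Set

$$\sigma=\frac1{L\sqrt d},\qquad q=\lceil L^{12}\tau^{3/2}d^{2/3}\rceil.$$

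**Clusters.** We draw sample points in correlated groups.

**Definition 3.** A *cluster* from $\mu=N(\bar x,\Sigma)$ is obtained by drawing independent vectors $\xi_1,\dots,\xi_{L^3}\sim N(0,\Sigma)$ and forming $q$ points $\bar x+L^{-3/2}\sum_i\pm\xi_i$. Each point has its own independent uniform signs.

**Lemma 7.** *If $\mu(\mathcal E)\ge1/q$, then a cluster from $\mu$ meets $\mathcal E$ with probability at least $1/4$.*

**Lemma 8.** *Draw $\tau L^2$ independent clusters from $\mu$, and run a batch on the functions $\ell_z$ for all their points $z$. With probability at least $1-2e^{-L}$, the conclusion of Lemma 6 holds and, if the batch is clean,*

$$\mu\big(\{z:\ \ell_z(w')+\|\nabla\ell_z\|_{H'^{-1}}>\gamma\}\big)<1/q. \tag{4}$$

**The Algorithm.** For positive definite matrices $H$ and $\Gamma$, let

$$\rho^*(H,\Gamma)=\max\Big\{d^{2/3},\ \max_{\|u\|_H=1}\|u\|_{\Gamma^{-1}}\Big\}.$$

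The routine $\mathrm{Stretch}(H,\Gamma)$ runs $O(L^2)$ steps of the power method on $F^\top\Gamma^{-1}F$ from a Gaussian start. It returns a vector $u$ with $\|u\|_H=1$ and the number $\rho=\max\{d^{2/3},\|u\|_{\Gamma^{-1}}\}$. With probability at least $1-e^{-L}$ it succeeds, meaning that $\rho\le\rho^*(H,\Gamma)\le2\rho$.

In Figure 2, the cloud is $N(x,\Sigma)$. The matrix $\Gamma$ is an approximation to $\Sigma$ whose inverse is cheap to maintain.

> **Figure 2: Algorithm for a fixed level $\gamma$.**
>
> Start from the initial state, with $x=0$ and $\Sigma=\sigma^2I$. Run $L$ *stages*, and return a sample from $N(x,\Sigma)$.
>
> A stage begins by setting $\Gamma=\Sigma$. It repeats the following *round* until the step sizes $\lambda$ of its moves sum to at least $1/8$.
>
> 1. Obtain $\rho$ from $\mathrm{Stretch}(H,\Gamma)$, and set $\lambda=1/(L^2\tau^{3/2}\rho)$.
> 2. Draw $\tau L^2$ clusters from $\mu=N((1-\lambda)x+\lambda w,\Sigma)$, and run a batch on the functions $\ell_z$ for their points $z$.
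> 3. If the batch is clean, obtain $u$ and $\rho'$ from $\mathrm{Stretch}(H',\Gamma)$. If moreover $\rho'>\rho/4$, make a *move*: with $\theta=\lambda/(L\rho')$, set
>
> $$x\leftarrow(1-\lambda)x+\lambda w',\qquad \Gamma\leftarrow\Gamma+\theta uu^\top,$$
>
> $$\Sigma\leftarrow\Sigma_++\theta uu^\top,\quad\text{where }\Sigma_+=\sigma^2M'^{-1}+(1-\lambda)^2(\Sigma-\sigma^2M'^{-1}).$$
>
> The state produced by the batch is kept whether or not there is a move.

Since $M$ only increases, we always have $\Sigma\succeq\sigma^2M^{-1}$, and therefore $(1-\lambda)^2\Sigma\preceq\Sigma_+\preceq\Sigma$. The step sizes of the moves in a stage sum to at most $1/4$, so the product of their factors $(1-\lambda)^2$ is at least $1/2$. By induction within a stage,

$$\Gamma/2\preceq\Sigma\preceq\Gamma,\qquad\text{and }\ \Gamma/2\preceq\Sigma_+\text{ just before each move.} \tag{5}$$

**Analysis.** Call a round *good* if its calls to $\mathrm{Stretch}$ succeed and the conclusion of Lemma 8 holds. The next three lemmas assume that all rounds so far are good.

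**Lemma 9.** *Let $X$ and $X'$ be distributed as the cloud before and after a move with step size $\lambda$. For every $\Delta>0$,*

$$\Pr[f(X')>\gamma+(1-\lambda)\Delta]\le\Pr[f(X)>\gamma+\Delta]+4/q.$$

**Lemma 10.** *There are at most $q/L$ moves and $\widetilde O(d/\tau)$ rounds.*

**Lemma 11.** *A round can be implemented with $\tau L^2q$ oracle calls and $\widetilde O(nd^{1+o(1)})$ further operations. Starting a stage takes $\widetilde O(d^{2.38})$ operations.*

Together they give the following theorem, from which we derive the main results in Appendix D.

**Theorem 12.** *Under Assumption 1, with probability at least $1/2$, the algorithm in Figure 2 returns a point $\hat x$ with $f(\hat x)\le\gamma+\varepsilon$ within $\widetilde O(d^{1.76})$ oracle calls and $\widetilde O(nd^{1.94})$ further operations.*

## 4 Conclusion

Linear sketching reduces the arithmetic cost of dense regression for every norm and every Lipschitz convex loss, and it brings high-accuracy convex minimization below cubic time.

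Several questions remain. Can subcubic time be combined with the optimal $\widetilde O(d)$ oracle calls? Can the time be lowered to that of computing $A^\top A$? Finally, our bounds count arithmetic operations, and we have not analyzed the precision that the algorithm needs.

## A Preliminaries

**Fact 13** ([LU18]). *A $d\times d^{0.31}$ matrix and a $d^{0.31}\times d$ matrix can be multiplied in $d^{2+o(1)}$ operations. The same holds for every permutation of the three dimensions.*

Note that $k=\widetilde O(d^{0.31})$. Splitting into blocks, a product whose dimensions are $\widetilde O(n)$, $\widetilde O(d)$ and $\widetilde O(k)$, in any order, takes $\widetilde O(nd^{1+o(1)})$ operations. We call such a product *thin*. We also use that products, inverses, Cholesky factors and maximal independent sets of columns of $d\times d$ matrices can be computed in $O(d^{2.38})$ operations.

**Fact 14** (see [Ver18, Chapter 4]). *Let $S\in\mathbb R^{k\times d}$ have independent $N(0,1/k)$ entries, let $U$ be a subspace of dimension $t\ge 1$, and let $\eta\in(0,1)$. Except with probability $\exp(O(t)-\Omega(\eta^2k))$, every $y\in U$ satisfies $\big|\|Sy\|_2^2-\|y\|_2^2\big|\le\eta\|y\|_2^2$.*

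**Fact 15** (Hypercontractivity [Nel73]). *Let $Z,Z'$ be jointly Gaussian, each with law $\mu=N(\bar x,\Sigma)$, with cross-covariance $\alpha\Sigma$. Then $\Pr[Z\in\mathcal E,\ Z'\in\mathcal E]\le\mu(\mathcal E)^{2/(1+|\alpha|)}$ for every measurable $\mathcal E$.*

**Fact 16.** *Let $\mu=N(\bar x,\Sigma)$ and $\mu'=N(\bar x',\Sigma')$. If $\|\bar x'-\bar x\|_{\Sigma^{-1}}$ and $\|\Sigma^{-1/2}\Sigma'\Sigma^{-1/2}-I\|_F$ are both at most $3/L^2$, then $\mu'(\mathcal E)\le3\mu(\mathcal E)+e^{-L}$ for every measurable $\mathcal E$.*

*Proof.* In coordinates in which $\mu'$ is standard, $\log(d\mu'/d\mu)$ is a quadratic polynomial whose mean and standard deviation are $O(L^{-2})$. By the Hanson–Wright inequality [Ver18, Chapter 6] and the Gaussian tail bound, it exceeds $1$ with $\mu'$-probability $e^{-\Omega(L^2)}$. Everywhere else, the density ratio is at most $e$. ∎

## B Missing Proofs in Section 2

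### B.1 Proof of Lemma 5

First note that $r_j(w)\le2s_j$ at all times. By (3), an insertion raises an old value $r_j(w)\le3s_j/2$ by at most $2\delta\sqrt{s_j/\beta}\le s_j/2$. It leaves the new function with value at most $\delta+2\delta^2$. A relaxation only increases a scale.

Suppose the lemma fails, and stop at the first moment when the weight exceeds $T$. The weight is then at most $2T$, so $\log_2s_j+2\le L/2$ for all $j$.

**Part I: a quadratic potential.** We maintain

$$Q(u)=\tfrac12\|u\|_2^2+\sum_j\varphi_j(r_j(u)),$$

where the $\varphi_j$ are univariate quadratics. An insertion creates $\varphi_j(t)=-t+\beta t^2/2$. A relaxation of $j$ from scale $2^i$ subtracts $\beta(t-z_i)^2/2^{i+2}$ from $\varphi_j$, where $z_i\in[2^{i-1},2^{i+1}]$ is the value of $r_j(w)$ at that moment.

By induction, $Q$ has Hessian $H$ and minimizer $w$. Indeed, the update in Definition 2 is the exact Newton step for the new quadratic, and a relaxation changes neither the value nor the gradient of $Q$ at $w$. An insertion changes $\min Q$ by

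$$-r(w)+\tfrac\beta2r(w)^2-\tfrac12(1-\beta r(w))^2\|a\|^2_{(H+\beta aa^\top)^{-1}}\ \ge\ -\delta-2\delta^2\ \ge\ -2\delta.$$

Hence $Q(w)\ge-2\delta m$. Expanding the squares gives $\varphi_j(t)=-c_j-y_jt+\beta t^2/(2s_j)$, where

$$c_j=\sum_i\frac{\beta z_i^2}{2^{i+2}}\ge\frac{\beta}{16}(s_j-1),\qquad y_j=1-\sum_i\frac{\beta z_i}{2^{i+1}}\in[1-\beta\log_2s_j,\ 1].$$

**Part II: comparison with $\mathcal B$.** The tangent line to $\varphi_j$ at $z=r_j(w)$ is

$$\bar\varphi_j(t)=-c_j-\frac{\beta z^2}{2s_j}-p_jt,\qquad\text{where }\ p_j=y_j-\frac{\beta z}{s_j}\in\Big[\frac12,\ 1+\frac{\beta|z|}{s_j}\Big].$$

For $t\ge-2\delta$, we have $-p_jt\le-t_+/2+2\delta p_j$. Since $2\delta\beta|z|/s_j-\beta z^2/(2s_j)\le2\beta\delta^2\le\delta$, it follows that

$$\bar\varphi_j(t)\le-c_j+3\delta-t_+/2.$$

The convex function $\frac12\|u\|_2^2+\sum_j\bar\varphi_j(r_j(u))$ has the same value and gradient as $Q$ at $w$. It is therefore at least $-2\delta m$ everywhere. Every $u\in\mathcal B$ has $\|u\|_2\le2$ and $r_j(u)\ge-2\delta$, so

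$$\frac\beta{16}\sum_j(s_j-1)+\frac12\sum_jr_j(u)_+\le2+5\delta m\qquad\text{for all }u\in\mathcal B. \tag{6}$$

**Part III: counting.** Let $m_0$ be the number of functions that were never relaxed. By (6),

$$m-m_0\le\sum_j(s_j-1)\le32L+m/2.$$

Thus $m\le2m_0+64L$, and the weight is at most $3m_0+128L$. By (6) again, each $r_j$ takes values in $[-2\delta,4+m]$ on $\mathcal B$, so $\|a_j\|_2\le(m+5)/\varepsilon$.

Build $N=I+\beta\sum_{j:s_j=1}a_ja_j^\top$ one term at a time, in order of insertion. The partial sum before term $j$ is at most the matrix $H$ just before the insertion of $r_j$. So each term multiplies the determinant by at least $1+\beta\delta^2/4$, and

$$(1+\beta\delta^2/4)^{m_0}\le\det N\le\big(1+m(m+5)^2/\varepsilon^2\big)^d\le e^{dL}.$$

Hence $m_0=O(dL^4)$. The weight is then $O(dL^4)$, which is less than $T$. This is a contradiction. ∎

### B.2 Proof of Lemma 6

Use the coordinates $u\mapsto F^{-1}(u-w)$. In them, the input center is $0$, the input matrix is $I$, and $\tilde\psi(v)=\psi(S^\top v)$. In this proof, $w$ and $H$ denote the true center and matrix after the operations recorded so far.

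Let $\eta=1/(10\tau^2)$. Consider all subspaces spanned by at most $\tau+1$ gradients of functions in $\mathcal C\cup\{r_1,\dots,r_m\}$. There are at most $e^{\tau L}$ of them, and $\eta^2k=\tau L^2/100$. By Fact 14, with probability at least $1-e^{-L}$, the map $S$ preserves squared norms up to a factor $1\pm\eta/2$ on all of them. We assume this event.

As long as the weight has grown by less than $\tau$, no scale has grown by a factor greater than $\tau$. Hence $H\succeq I/\tau$.

We show by induction that at the start of each iteration, the operations so far are legal, $K$ is positive definite, and every function $\psi$ in $\mathcal C$ or in the state satisfies

$$|\tilde\psi(v)-\psi(w)|\le\delta\|\nabla\psi\|_{H^{-1}},\qquad \|\nabla\psi\|_{H^{-1}}\le\sqrt2\,\|\nabla\tilde\psi\|_{K^{-1}}\le2\|\nabla\psi\|_{H^{-1}}. \tag{7}$$

**Legality so far implies (7).** Let $U$ be spanned by $\nabla\psi$ and the gradients involved in the operations so far. Inserted gradients are multiples of gradients from $\mathcal C$, so $U$ is one of the subspaces above. We follow the batch from its beginning, with this $U$ fixed. At all times $w\in U$ and $v\in SU$, and the matrices $H-I$ and $K-I$ are supported on $U$ and $SU$ respectively.

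Define $J:SU\to U$ by $Jv=P_US^\top v$, where $P_U$ is the orthogonal projection onto $U$. Its adjoint is the restriction of $S$ to $U$. So $E=JJ^\top$ satisfies $\|E^{-1}-I\|\le\eta$ on $U$. On $SU$ we have

$$K=I+J^\top(H-I)J=J^\top\tilde HJ,\qquad\text{where }\ \tilde H=H+E^{-1}-I.$$

Since $I\preceq\tau H$, we get $(1-\eta\tau)H\preceq\tilde H\preceq(1+\eta\tau)H$ on $U$. Thus $K$ is positive definite and $\|\nabla\tilde\psi\|_{K^{-1}}=\|\nabla\psi\|_{\tilde H^{-1}}$. This gives the second part of (7).

Put $\tilde w=Jv$ and $e=w-\tilde w$. Every affine function $\phi$ with gradient in $U$ has $\tilde\phi(v)=\phi(\tilde w)$. So it suffices to show that $\|e\|_H\le\delta$.

A relaxation leaves $e$ unchanged and decreases $H$. Now consider an insertion, and mark the new quantities by $+$. We have $r(\tilde w)=\tilde r(v)=0$, so $r(w)=\langle a,e\rangle$. Also $\tilde w_+=\tilde w+\tilde H_+^{-1}a$. Therefore

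$$e_+=e-\beta H_+^{-1}aa^\top e+(H_+^{-1}-\tilde H_+^{-1})a=H_+^{-1}He+(H_+^{-1}-\tilde H_+^{-1})a.$$

In the norm $\|\cdot\|_{H_+}$, the first term on the right is at most $\|e\|_H$, because $H_+\succeq H$. The second is at most $2\eta\tau\|a\|_{H_+^{-1}}\le2\eta\tau\delta$. Summing over the insertions gives $\|e\|_H\le2\eta\tau^2\delta\le\delta$.

**(7) implies that the next operation is legal.** By (3) and (7),

$$|\tilde r_j(v)-r_j(w)|\le\delta\sqrt{s_j/\beta}\le s_j/2.$$

So a relaxation in case (a) is legal, and condition 1 of Definition 2 holds in case (b). In case (b) we have $\nu>0$, since a constant function $\ell\le f$ is smaller than $\gamma$. Condition 2 follows from (7). For $u\in\mathcal B$, we have $\ell(u)\le\gamma<t+2\nu$, which is condition 3. This completes the induction.

Finally, suppose the batch is clean. We have seen that $H'\succeq I/\tau$. Each insertion moves the center by at most $2\delta\sqrt\tau$ in the input norm, so the total displacement is at most $\tau^{3/2}$. Since case (b) does not apply, (7) gives $\ell(w')+\|\nabla\ell\|_{H'^{-1}}\le t+2\nu\le\gamma$ for every $\ell\in\mathcal C$. ∎

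## C Missing Proofs in Section 3

### C.1 Proof of Lemma 7

Let $p=\mu(\mathcal E)$, and let $Y$ be the number of points of the cluster in $\mathcal E$. Each point has law $\mu$, so $\mathbf E\,Y=qp\ge1$.

Given their signs, two of the points are jointly Gaussian with cross-covariance $\alpha\Sigma$, where $\alpha$ is an average of $L^3$ independent signs. By Hoeffding's inequality, $|\alpha|>1/L$ with probability at most $2e^{-L/2}\le p^2$. Otherwise, by Fact 15, both points lie in $\mathcal E$ with probability at most $p^{2-2/L}\le p^2q^{2/L}\le2p^2$.

Hence $\mathbf E\,Y^2\le qp+3q^2p^2\le4q^2p^2$, and $\Pr[Y>0]\ge(\mathbf E\,Y)^2/\mathbf E\,Y^2\ge1/4$. ∎

### C.2 Proof of Lemma 8

Condition on the input state and on $S$, which are independent of the clusters. A *transcript* is a sequence of at most $\tau$ entries. Each entry is either an index $j$ to relax or the position of a sample to insert. There are at most $e^{\tau L}$ transcripts.

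Fix a transcript, and execute it with the formulas of Figure 1, without the tests. The resulting pair $(w',H')$ depends only on the samples that the transcript names. These lie in at most $\tau$ clusters. Conditioning on those clusters determines the set $\mathcal E$ in (4). If some formula is undefined, take $\mathcal E=\emptyset$.

If $\mu(\mathcal E)\ge1/q$, then by Lemma 7 all the other clusters miss $\mathcal E$ with probability at most $(3/4)^{\tau(L^2-1)}$. By a union bound, except with probability $e^{-L}$, every transcript whose set has measure at least $1/q$ has a sample in that set.

The conclusion of Lemma 6 fails with probability at most $e^{-L}$. When it holds, the set produced by a clean batch contains no sample. This proves (4). ∎

### C.3 Proof of Lemma 9

Let $x,\Sigma,\Gamma$ denote the values before the move, and let $\mu'$ be the new cloud.

**Part I: $\mu'$ is close to $\mu$.** The two means differ by $\lambda(w'-w)$. By (5) and Lemma 6,

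$$\lambda\|w'-w\|_{\Sigma^{-1}}\le\lambda\sqrt2\,\rho^*(H,\Gamma)\,\tau^{3/2}\le3/L^2.$$

The eigenvalues of $\Sigma^{-1/2}\Sigma_+\Sigma^{-1/2}-I$ lie in $[-2\lambda,0]$. So its Frobenius norm is at most $2\lambda\sqrt d\le2/L^2$. Since $H'\succeq H/\tau$, we have $\rho'\le2\sqrt\tau\rho$. The rank-one term therefore adds at most

$$\theta\|u\|_{\Sigma^{-1}}^2\le2\theta\rho'^2=2\lambda\rho'/L\le4/L^3.$$

By Fact 16, the set $\mathcal E$ in (4) has $\mu'(\mathcal E)\le3/q+e^{-L}$.

**Part II: a coupling.** Take independent vectors $\xi_1\sim N(0,\sigma^2M'^{-1})$ and $\xi_2\sim N(0,\Sigma-\sigma^2M'^{-1})$, and let $X=x+\xi_1+\xi_2$. The vector $\xi=\xi_1+(1-\lambda)\xi_2$ has covariance $\Sigma_+$.

Let $\omega=\|u\|_{\Sigma_+^{-1}}$, which is at most $\sqrt2\rho'$ by (5). Then $\zeta=\langle u,\Sigma_+^{-1}\xi\rangle/\omega$ is a standard Gaussian, and $\mathbf E[\zeta\xi]=u/\omega$. Choose $c\ge0$ with $2\lambda c/\omega+\lambda^2c^2=\theta$. Then $c\le\theta\omega/(2\lambda)\le1/L$. Define

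$$W=w'+\xi_1+c\zeta u,\qquad X'=(1-\lambda)X+\lambda W=(1-\lambda)x+\lambda w'+\xi+\lambda c\zeta u.$$

The vector $X'$ is Gaussian with covariance $\Sigma_++\theta uu^\top$, so it has law $\mu'$.

**Part III: descent.** We have $\|\xi_1\|_{H'}^2\le\|\xi_1\|_{M'}^2$, and the latter is $1/(L^2d)$ times a chi-squared variable with $d$ degrees of freedom. Also $\|c\zeta u\|_{H'}\le|\zeta|/L$. Thus $\|W-w'\|_{H'}\le1$ except with probability $2e^{-L}$.

If this holds and $X'\notin\mathcal E$, then $\ell_{X'}(W)\le\gamma$, and (2) gives

$$f(X')-\gamma\le(1-\lambda)(f(X)-\gamma).$$

The exceptional probability is at most $3/q+3e^{-L}\le4/q$. ∎

### C.4 Proof of Lemma 10

**Moves.** Consider any initial segment of one stage. A move with $\rho\le4d^{2/3}$ has $\lambda\ge1/(4L^2\tau^{3/2}d^{2/3})$. There are at most $L^2\tau^{3/2}d^{2/3}$ such moves.

Every other move has $\rho'>\rho/4>d^{2/3}$, and hence $\rho'=\|u\|_{\Gamma^{-1}}$. It increases $\log\det\Gamma$ by

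$$\log(1+\theta\rho'^2)=\log(1+\lambda\rho'/L)\ge\frac1{8L^3\tau^{3/2}}. \tag{8}$$

We now bound the total increase. Let $\Gamma_0$ and $M_0$ be the matrices at the start of the stage, so that $\Gamma_0^{-1}\preceq\sigma^{-2}M_0$. Let $D=\sum_i\theta_iu_iu_i^\top$, summed over the moves of the segment. Note that $\sum_i\theta_i\le d^{-2/3}$.

Write $M_0=M_1+M_2$, where $M_2$ collects the terms $\beta a_ja_j^\top$ of $M_0$ whose scale exceeds $d^{1/3}$ at the end of the segment. By Lemma 5, $M_2$ has rank at most $T/d^{1/3}$. Every matrix $H$ that occurs in the segment satisfies $M_1\preceq d^{1/3}H$ and $M_2\preceq TH$. Each $u_i$ is a unit vector for one of these matrices, so

$$\operatorname{tr}(M_1D)\le d^{-1/3},\qquad\operatorname{tr}(M_2D)\le T.$$

For positive semidefinite $P_1$ and $P_2$, we have $\log\det(I+P_1+P_2)\le\operatorname{tr}P_1+\log\det(I+P_2)$. Therefore

$$\begin{aligned}\log\frac{\det(\Gamma_0+D)}{\det\Gamma_0}&\le\log\det\big(I+\sigma^{-2}D^{1/2}M_0D^{1/2}\big)\\&\le\sigma^{-2}d^{-1/3}+\frac{T}{d^{1/3}}\log(1+T/\sigma^2)\ \le\ 2L^6d^{2/3}.\end{aligned}$$

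Together with (8), this shows that a stage has at most $L^{10}\tau^{3/2}d^{2/3}$ moves. The $L$ stages thus have at most $q/L$ moves.

**Other rounds.** A batch that is not clean raises the weight by at least $\tau$. By Lemma 5, there are at most $T/\tau$ such batches.

A clean round without a move leaves $\Gamma$ unchanged and has

$$\rho^*(H',\Gamma)\le2\rho'\le\rho/2\le\rho^*(H,\Gamma)/2.$$

Since $\Gamma^{-1}\preceq\sigma^{-2}M\preceq\sigma^{-2}TH$, we always have $1\le\rho^*\le\sqrt T/\sigma$. So at most $L$ such rounds can be consecutive.

The number of rounds is therefore $O(L(T/\tau+q))$. This is $\widetilde O(d/\tau)$, because $\tau^{5/2}=O(d^{1/3})$. ∎

### C.5 Proof of Lemma 11

We store the state, the vector $x$, the matrix $\Gamma^{-1}$, and matrices $F$, $F_M$ and $V$ such that

$$FF^\top=H^{-1},\qquad F_MF_M^\top=M^{-1},\qquad\Sigma=\sigma^2M^{-1}+VV^\top.$$

The matrix $V$ gains at most one column per insertion and one per move, so it has $\widetilde O(d)$ columns. A round has $\tau L^2q=\widetilde O(d)$ sample points.

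**Sampling.** The clusters use $\widetilde O(\tau)$ Gaussian vectors $\xi_i=\sigma F_Mg_i+Vg_i'$, where $g_i$ and $g_i'$ are standard. We compute them and their images under $A$ by thin products, and we also multiply the mean of $\mu$ by $A$. Each oracle input $y=Az-b$ is then formed in $\widetilde O(n)$ operations.

**Sketching.** Let $Y=FS^\top$. If the oracle returns the subgradient $h$ at $y$, then

$$\tilde\ell_z(v)=\mathcal L(y)+\langle h,Aw-b-y\rangle+\langle(AY)^\top h,v\rangle.$$

We obtain $Y$, $AY$, all the vectors $(AY)^\top h$, and all the vectors $Y^\top a_j$ by thin products. The constant terms cost $O(n)$ each.

**The loop.** We maintain $K^{-1}\nabla\tilde\psi$ for all $\widetilde O(d)$ functions by the Sherman–Morrison formula. An iteration costs $\widetilde O(dk)$, so the loop costs $\widetilde O(dk\tau)\le\widetilde O(d^2)$.

**Applying the operations.** One thin product gives the true gradients $A^\top h$ of the inserted samples. Let $O$ be an orthonormal basis for the span of the vectors $F^\top a$, over all gradients $a$ in the recorded operations. Computing it takes one thin product and $O(d\tau^2)$ further operations.

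In the coordinates $u=w+FOy$, the operations take place in dimension at most $\tau$. We execute them there in $O(\tau^4)$ operations, which gives a center $y$ and a matrix $H_O$. With $ZZ^\top=H_O^{-1}$, we set

$$w'=w+FOy,\qquad F'=F+FO(Z-I)O^\top.$$

Then $F'F'^\top=H'^{-1}$, and only thin products are needed.

We update $F_M$ in the same way, using only the inserted gradients. If $O_M$ and $M_O\succeq I$ are the corresponding basis and small matrix, then

$$M^{-1}-M'^{-1}=F_MO_M(I-M_O^{-1})O_M^\top F_M^\top.$$

We factor $I-M_O^{-1}$ and append $\sigma$ times the resulting columns to $V$. This keeps $\Sigma$ unchanged.

**The remaining steps.** A call to $\mathrm{Stretch}$ costs $\widetilde O(d^2)$. A move multiplies $V$ by $1-\lambda$, appends the column $\sqrt\theta\,u$, and updates $\Gamma^{-1}$ by the Sherman–Morrison formula. This also costs $\widetilde O(d^2)$. At the start of a stage, we form and invert $\Sigma$ in $\widetilde O(d^{2.38})$ operations. ∎

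### C.6 Proof of Theorem 12

If all earlier rounds are good, the next one is good with probability at least $1-4e^{-L}$. By Lemma 10 and a union bound, with probability at least $0.9$ all rounds are good and there are $\widetilde O(d/\tau)$ of them. Assume this event.

By Lemma 11, the number of oracle calls is

$$\widetilde O(dq)=\widetilde O(\tau^{3/2}d^{5/3})\le\widetilde O(d^{1.76}),$$

and the number of further operations is $\widetilde O(nd^{2+o(1)}/\tau+d^{2.38})\le\widetilde O(nd^{1.94})$.

Assumption 1 gives $f(0)\le\gamma+1$. So under the initial cloud, $f\le\gamma+2$ except with probability $e^{-L}$. The cloud changes only in moves, and the product of the factors $1-\lambda$ over all moves is at most $e^{-L/8}\le\varepsilon/2$. Applying Lemma 9 to each of the at most $q/L$ moves, we find that the output satisfies

$$\Pr[f(\hat x)>\gamma+\varepsilon]\le e^{-L}+4/L\le0.1.\qquad∎$$

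## D Missing Proofs of Main Theorems

### D.1 Proof of Theorem 2

Let $f_1(x)=f(x)+G(\|x\|_2-R)_+$. This function has the form (1) after we append the rows of $I_d$ to $A$. It is $2G$-Lipschitz and equals $f$ on the ball of radius $R$. The projection $\hat x$ of any point $x$ onto that ball satisfies $f(\hat x)\le f_1(x)$.

Now rescale. It suffices to find, for the $1$-Lipschitz function $f_2(u)=f_1(Ru)/(2GR)$, a point of value at most $\mathrm{OPT}+4\varepsilon'$. Here $\varepsilon'=\varepsilon/8$, and $\mathrm{OPT}$ is the minimum of $f_2$ on the unit ball.

We maintain a number $\gamma_-\le\mathrm{OPT}$, a number $\gamma_+$, and a point of value at most $\gamma_+$. Initially $\gamma_-=f_2(0)-1$ and $\gamma_+=f_2(0)$. While $\gamma_+-\gamma_->4\varepsilon'$, let $\gamma$ be the midpoint, and run Figure 2 with accuracy $\varepsilon'$ independently $O(\log(1/\varepsilon'))$ times. We abort a run if it exceeds the bounds of Theorem 12 or meets an undefined operation.

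- If some output has value at most $\gamma+\varepsilon'$, we keep it and set $\gamma_+=\gamma+\varepsilon'$.
- Otherwise we set $\gamma_-=\gamma-\varepsilon'$.

The second update can be wrong only if Assumption 1 holds and every run fails. Each iteration shrinks the interval to at most $3/4$ of its length, so there are $O(\log(1/\varepsilon'))$ iterations. By Theorem 12, all of them are correct with probability at least $0.9$. ∎

### D.2 Proof of Theorem 1

Compute $A^\top A$ and discard dependent columns of $A$. Compute a matrix $Z$ such that $AZ$ has orthonormal columns, and compute the least squares solution $x_0$. Let $\Delta=\|Ax_0-b\|_2$. All of this takes $O(nd^{1.38})$ operations. If $\Delta=0$, return $x_0$.

Otherwise, the function $f(u)=\|AZu+Ax_0-b\|$ is $\kappa$-Lipschitz, and its minimum is at least $\Delta$. The vector $Ax_0-b$ is orthogonal to the columns of $A$, so a minimizer $u$ satisfies

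$$\|u\|_2\le\|AZu+Ax_0-b\|_2\le f(u)\le f(0)\le\kappa\Delta.$$

Apply Theorem 2 with $G=\kappa$, $R=\kappa\Delta$ and accuracy $\varepsilon/\kappa^2$. Its output $\hat u$ has additive error at most $\varepsilon\Delta$. Return $x_0+Z\hat u$. ∎

### D.3 Proof of Corollary 4

Subtract a constant so that the empty set has value zero. The Lovász extension $f$ is convex on $\mathbb R^d$ and $G$-Lipschitz for $G=2U\sqrt d$. Its value and a subgradient are found by sorting and $d$ evaluations. On $[0,1]^d$, its minimum is the minimum of the set function, and $f(x)$ is an average of the values of the level sets of $x$ [Lov83].

Apply Corollary 3 to $f(x)+G\cdot\mathrm{dist}(x,[0,1]^d)$, with $R=\sqrt d$ and additive error $1/2$. Project the output onto the cube, and return its best level set. The value of this set is within $1/2$ of the minimum, so by integrality it is optimal. ∎
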